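\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cat}{Cat}
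\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\init}{in}
\newcommand{\HG}{\Hilb^{\mathrm{Gor}}_d(\Aff^n)}

\begin{document}

\title{Disconnectedness of the Gorenstein locus of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert schemes of points, Gorenstein algebras, apolarity, catalecticant matrices}

\begin{abstract}
We prove that for every sufficiently large $n$ there is a $d$ such that the Gorenstein locus of the Hilbert scheme of $d$ points on $\Aff^n$ is disconnected. We construct smooth connected components that contain no smoothable scheme, and show that there can be $\exp(d^{1-o(1)})$ of them. The proof combines apolarity, convexity of Kempf--Ness functions and a random construction of sparse forms.
\end{abstract}
\maketitle

\tableofcontents

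\section{Introduction}

One of the first questions about a moduli space is whether any two of its objects can be joined by a chain of families. For the Hilbert scheme $\Hilb_d(\Aff^n)$ of $d$ points on the complex affine space the answer is positive, as in Hartshorne's connectedness theorem \cite{Har66}: every ideal degenerates to a monomial ideal, and every monomial ideal of finite colength is smoothable. The \emph{Gorenstein locus} $\HG$ is the open subscheme parametrising Gorenstein subschemes. It governs the equations of secant varieties of high Veronese embeddings \cite{BB14}, and its oriented version gives a model for hermitian K-theory \cite{HJNY22}. The connectedness argument does not apply to it, since initial ideals of Gorenstein ideals are rarely Gorenstein. In this text we decide whether the Gorenstein locus is nevertheless always connected.

It is connected in several ranges. For $n\le 3$ it is smooth and irreducible, see \cite{KM98}. For $d\le 13$ it is irreducible by a theorem of Casnati, Jelisiejew and Notari \cite{CJN15}. Every Gorenstein algebra of degree $d\geq 3$ degenerates to the apolar algebra of a quadric of rank $d-2$, see Hoyois, Jelisiejew, Nardin and Yakerson \cite{HJNY22}, so the locus is also connected for $n\ge d-1$. In the other direction, it has been known since the work of Emsalem and Iarrobino \cite{EI78, Iar84} that it can be reducible. Further irreducible components were found in \cite{IK99, Sza23}, and Oszer \cite{Osz26} proved that it can be non-reduced. Disconnected examples are known for toric and multigraded Hilbert schemes \cite{San05, Cid26}, but to our knowledge none was known for the Gorenstein locus. We prove the following.

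\begin{theorem}[Corollary \ref{cor:main}]\label{thm:intro-main}
For every sufficiently large $n$ there is a $d$ such that $\HG$ is disconnected. More precisely, it has a connected component which is smooth and irreducible and contains no smoothable scheme.
\end{theorem}

Thus some finite Gorenstein subschemes of $\Aff^n$ cannot be joined to a reduced scheme by any chain of Gorenstein deformations and degenerations inside $\Aff^n$.

Our examples are apolar algebras of polynomials of degree $2k$ whose top form is sparse. For a set $\Sigma$ of monomials of degree $2k$, let $W$ be the space of forms supported on $\Sigma$, and let $W^\circ\subseteq W$ be the open subset where the middle catalecticant has the largest rank. We call $\Sigma$ a \emph{stiff code} if its elements are far apart, this rank is almost full, and the divisors of elements of $\Sigma$ satisfy a few combinatorial conditions, see Definition \ref{def:stiff}. Let $\cZ(\Sigma)$ be the set of translates of the schemes $\Spec(S/f^\perp)$, where $S$ is the coordinate ring of $\Aff^n$ and $f$ is a polynomial with top form in $\GL_n\cdot W^\circ$.

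\begin{theorem}[Theorem \ref{thm:component}]\label{thm:intro-component}
If $\Sigma$ is a stiff code, then $\cZ(\Sigma)$ is a smooth connected component of a Gorenstein locus.
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item We compute the square of the apolar ideal of every $F\in W^\circ$, using only relations that can be read off from $\Sigma$. This shows that the Hilbert scheme is smooth along the whole of $\cZ(\Sigma)$, of dimension $\dim\cZ(\Sigma)$. Small tangent spaces are the classical way to find irreducible components \cite{EI78, IK99, Jel19}. There one good point suffices, while we have to control every point.
\item We show that a limit of forms in $\GL_n\cdot W$ with catalecticant of almost full rank lies in $\GL_n\cdot W$ again. We start from the observation of Dadok and Kac \cite{DK85} that a vector with sparse support has diagonal moment map, and prove a quantitative converse for our forms.
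\item Our algebras have no relations of degree less than $k$. As for compressed algebras \cite{Iar84}, the terms of lower degree then do not affect the length. It follows that the rank of the catalecticant cannot drop in a Gorenstein limit, so $\cZ(\Sigma)$ is closed by (2).
\end{enumerate}

We obtain stiff codes by the probabilistic method.

\begin{theorem}[Theorem \ref{thm:existence}]
For every sufficiently large $n$ there is a stiff code with $k=\lfloor n^{0.66}\rfloor$.
\end{theorem}

The construction gives many codes, and therefore many components.

\begin{theorem}[Theorem \ref{thm:many}]
There are integers $d=d(n)\to\infty$ such that $\HG$ has at least $\exp(d^{1-o(1)})$ connected components as $n\to\infty$.
\end{theorem}

The argument needs $n$ to be very large. It does not decide whether the Gorenstein locus is connected for small $n\ge4$.

\subsection{Organization}
In Section \ref{sec:prelim} we fix notation and recall Macaulay duality and Kempf--Ness functions. In Section \ref{sec:main} we define stiff codes and prove Theorem \ref{thm:intro-component}. In Section \ref{sec:random} we construct stiff codes and count the resulting components.

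\section{Preliminaries}\label{sec:prelim}

We work over $\CC$. Theorem \ref{thm:intro-main} then holds over every algebraically closed field of characteristic zero by base change. We use the following notation.
\begin{itemize}
\item $S=\CC[x_1,\dots,x_n]$. The set of monomials of degree $j$ is $M_j$, and $N_j=|M_j|$.
\item For a monomial $m$, we write $\sigma(m)$ for the number of variables dividing $m$.
\item For monomials $m,m'$ we put $[m,m']=\deg\gcd(m,m')$.
\item $P_j=S_j^\vee$ and $P=\bigoplus_jP_j$. We view a form $F\in P_j$ as a function on $M_j$.
\item $V=P_1$, and $X_1,\dots,X_n$ is the basis of $V$ dual to $x_1,\dots,x_n$. We identify $P_j$ with the space $\Sym^jV\subseteq V^{\otimes j}$ of symmetric tensors. The group $\GL_n=\GL(V)$ acts on it.
\end{itemize}

\subsection{Macaulay duality}
The ring $S$ acts on $P$ by $(g\circ f)(h)=f(gh)$. We write $f^\perp\subseteq S$ for the annihilator of $f\in P$. By Macaulay duality, see \cite{IK99}, the assignment $I\mapsto I^\perp$ is a bijection between ideals of colength $d$ supported at the origin and submodules of $P$ of dimension $d$. The algebra $S/I$ is Gorenstein if and only if $I^\perp=S\circ f$ for some $f$. In this case $I=f^\perp$, and $f$ is unique up to the action of a unit of $S/I$. In particular $I$ determines the top form of $f$ up to a scalar.

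For $F\in P_{2k}$, the \emph{catalecticant} $\Cat(F)$ is the bilinear form $(g,h)\mapsto F(gh)$ on $S_k$. Its kernel is $(F^\perp)_k$.

\begin{lemma}\label{lem:length}
Let $f\in P_{\le 2k}$ and let $F$ be its component of degree $2k$. Then
\begin{equation}\label{eq:length}
\dim S/f^\perp\le \rk\Cat(F)+2\sum_{j<k}N_j .
\end{equation}
If $(F^\perp)_{k-1}=0$, then equality holds. In this case, writing $d$ for the common value, we have
\[
\dim T_{[f^\perp]}\Hilb_d(\Aff^n)\le \dim S/(F^\perp)^2-d .
\]
\end{lemma}
\begin{proof}
The space $S\circ f$ is contained in $S_{<k}\circ f+S_k\circ F+P_{<k}$, which gives \eqref{eq:length}. Suppose that $(F^\perp)_{k-1}=0$. The Hilbert function of $S/F^\perp$ is symmetric, so the colength of $F^\perp$ is the right hand side of \eqref{eq:length}. Put $I=f^\perp$ and let $\init(I)$ be its ideal of lowest degree forms. We have $\init(I)\subseteq F^\perp$, and $\init(I)$ has the same colength as $I$. Hence equality holds in \eqref{eq:length} and $\init(I)=F^\perp$.

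The tangent space at $[I]$ is $\Hom_{S/I}(I/I^2,S/I)$, see \cite[Theorem 2.4]{Har10}. Since $S/I$ is Gorenstein, its dimension is $\dim I/I^2=\dim S/I^2-d$. Finally $\init(I^2)\supseteq(F^\perp)^2$.
\end{proof}

\begin{lemma}\label{lem:maxrank}
Let $W\subseteq P_{2k}$ be a linear subspace and let $F\in W$ maximise $\rk\Cat$ on $W$. Then $G(gg')=0$ for all $G\in W$ and $g,g'\in(F^\perp)_k$.
\end{lemma}
\begin{proof}
Take a largest nonsingular submatrix of $\Cat(F)$, with determinant $\Delta$, and border it by the row $g$ and the column $g'$. The corresponding minor of $\Cat(F+sG)$ equals $sG(gg')\Delta+O(s^2)$, and it vanishes for all $s$.
\end{proof}

\subsection{Hermitian forms}\label{sub:hermitian}
Let $\cQ$ be the space of positive definite Hermitian forms on $V$ of determinant one. It is a complete simply connected Riemannian manifold of nonpositive curvature, see \cite[Chapter II.10]{BH99}. The geodesics through $q\in\cQ$ are
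\[
q_s(v,w)=q(e^{s\xi}v,e^{s\xi}w),
\]
where $\xi$ is traceless and $q$-self-adjoint. We normalise the metric so that the speed of this geodesic is $\|\xi\|=\sqrt{\tr\xi^2}$.

A form $q$ induces a Hermitian form on $V^{\otimes j}$, and hence on $P_j$. For $0\neq F\in P_{2k}$ the \emph{Kempf--Ness function} $\varphi_F(q)=\log|F|_q$ is smooth and convex along geodesics \cite{KN79}. Define a $q$-self-adjoint operator $\rho$ on $V$, of trace one, by
\[
\tr(\rho A)=\frac{\langle(A\otimes1\otimes\dots\otimes1)F,F\rangle_q}{|F|_q^2}\qquad\text{for all }A\in\operatorname{End}(V).
\]
Differentiating along the geodesic above gives
\begin{equation}\label{eq:gradient}
\nabla\varphi_F(q)=2k\left(\rho-\tfrac1n\right).
\end{equation}

We multiply symmetric tensors by symmetrising, so that $\bigoplus_j\Sym^jV$ is a polynomial ring. The next lemma is a version of Marcus's inequality for permanents \cite{Mar63}.

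\begin{lemma}\label{lem:marcus}
Let $X\in V$ satisfy $|X|_q=1$, and let $H\in\Sym^{j-1}V$ be divisible by $X^{a-1}$. Then $|XH|_q^2\ge\frac aj|H|_q^2$.
\end{lemma}
\begin{proof}
Extend $X=Y_1$ to an orthonormal basis $Y_1,\dots,Y_n$. The monomials $Y^e$ of degree $j$ are orthogonal and $|Y^e|_q^2=e_1!\cdots e_n!/j!$. So multiplication by $Y_1$ multiplies the squared norm of each monomial of $H$ by at least $a/j$.
\end{proof}

\section{The main example}\label{sec:main}

In this section we fix $k$ with
\begin{equation}\label{eq:kn}
k\le n\qquad\text{and}\qquad 2^k\ge2^{17}n.
\end{equation}
Let $\Sigma\subseteq M_{2k}$. We call its elements \emph{codewords}. Let $W\subseteq P_{2k}$ be the space of forms vanishing on $M_{2k}\setminus\Sigma$. We write $r(\Sigma)$ for the largest value of $\rk\Cat$ on $W$, and $W^\circ$ for the dense open subset of $W$ where it is attained. We need some terminology.
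\begin{itemize}
\item A monomial is \emph{uncovered} if it divides no codeword, and \emph{private} if it divides exactly one codeword.
\item A \emph{substitute set} for $z\in M_k$ is a set $\cY$ of private monomials of degree $k$ such that, for every codeword of the form $zw$, there is $y\in\cY$ with $yw\in\Sigma$.
\item Let $i\ne j$. A monomial $m\in M_{2k}$ is \emph{$(i,j)$-eligible} if $mx_j/x_i$ is a squarefree monomial. Two codewords are \emph{$(i,j)$-linked} if they can be written as $zw$ and $z'w$, where $z,z'\in M_k$ are private, $x_i$ divides $w$, and $wx_j/x_i$ is uncovered.
\end{itemize}

\begin{definition}\label{def:stiff}
The set $\Sigma$ is a \emph{stiff code} if the following conditions hold.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Distinct codewords satisfy $[m,m']\le1.01k$, and every codeword has $\sigma(m)\ge4$.
\item\label{S2} $r(\Sigma)\ge(1-10^{-8}k/n)N_k$.
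\item\label{S3} Every $e\in M_{k-1}$ divides a codeword $m$ such that $m/e$ is private.
\item\label{S4} Every codeword is a product of two private monomials of degree $k$.
\item\label{S5} If $u\in M_{2k}$ is squarefree and $[u,m]\le2k-2$ for all codewords $m$, then $u$ is a product of two uncovered monomials of degree $k$.
\item\label{S6} If $u\in M_{2k}\setminus\Sigma$ is not squarefree, then $u=zz'$, where $z,z'\in M_k$ have substitute sets $\cY,\cY'$ such that $\sigma(yz')$, $\sigma(zy')$ and $\sigma(yy')$ exceed $\sigma(u)$ for all $y\in\cY$ and $y'\in\cY'$.
\item\label{S7} For all $i\neq j$, any two $(i,j)$-eligible codewords are joined by a chain of $(i,j)$-linked codewords.
\end{enumerate}
\end{definition}

For the rest of the section we fix a stiff code $\Sigma$.

\subsection{The square of the apolar ideal}
Fix $F\in W^\circ$. Put $J=F^\perp$ and $c_m=F(m)$.

\begin{lemma}\label{lem:nonzero}
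We have $c_m\ne0$ for all $m\in\Sigma$, and $J_{k-1}=0$.
\end{lemma}
\begin{proof}
Write $m=zw$ as in \ref{S4}. If $c_m=0$, then $z,w\in J_k$. This contradicts Lemma \ref{lem:maxrank}, applied to the form supported on $m$.

Let $g=\sum_ea_ee\in J_{k-1}$. Given $e$, take $m$ as in \ref{S3}. Since $m/e$ is private, we get $0=F(g\cdot m/e)=a_ec_m$. Hence $g=0$.
\end{proof}

For $i\neq j$ define $D_{ij}F\in P_{2k}$, and for each $j$ define $D_jF\in P_{2k+1}$, by
\[
(D_{ij}F)(g)=F\Big(x_i\frac{\partial g}{\partial x_j}\Big),\qquad (D_jF)(g)=F\Big(\frac{\partial g}{\partial x_j}\Big).
\]
These forms vanish on $J^2$, because a derivation maps $J^2$ into $J$. Write $m_j$ for the exponent of $x_j$ in $m$. The form $D_{ij}F$ is supported on the monomials $mx_j/x_i$ with $m\in\Sigma$ divisible by $x_i$, and its value there is $(m_j+1)c_m$. By \ref{S1} these supports are disjoint from each other and from $\Sigma$, and by \ref{S3} they are nonempty. So the space
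\[
W'=W+\langle D_{ij}F:i\neq j\rangle
\]
has dimension $|\Sigma|+n^2-n$.

\begin{proposition}\label{prop:square}
The module $(J^2)^\perp$ equals $W'$ in degree $2k$, is spanned by $D_1F,\dots,D_nF$ in degree $2k+1$, and is zero in higher degrees.
\end{proposition}
\begin{proof}
\emph{Degree $2k$.} By Lemma \ref{lem:nonzero} we have $(J^2)_{2k}=(J_k)^2$, so $W'\subseteq(J^2)^\perp$ by Lemma \ref{lem:maxrank}. Conversely, let $G\in P_{2k}$ vanish on $J^2$. Uncovered monomials lie in $J$. If $m=zw$ and $m'=z'w$ are $(i,j)$-linked, then also $c_{m'}z-c_mz'\in J$. Multiplying this element by $wx_j/x_i\in J$ and applying $G$, we get
\[
\frac{G(mx_j/x_i)}{c_m}=\frac{G(m'x_j/x_i)}{c_{m'}}.
\]
By \ref{S7} this ratio takes a single value $a_{ij}$ on the $(i,j)$-eligible codewords. We subtract from $G$ the form $\sum a_{ij}D_{ij}F$ and a suitable element of $W$. After this $G$ vanishes on $\Sigma$ and on every squarefree $u$ with $[u,m]=2k-1$ for some codeword $m$. By \ref{S5} it vanishes on all other squarefree monomials too.

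We prove that $G(u)=0$ for all $u$, by descending induction on $\sigma(u)$. We may assume that $u\notin\Sigma$ is not squarefree. Write $u=zz'$ as in \ref{S6}. For each codeword $zw$ choose $y_w\in\cY$ with $y_ww\in\Sigma$. Since the $y_w$ are private,
\[
z-\sum_{w\,:\,zw\in\Sigma}\frac{c_{zw}}{c_{y_ww}}\,y_w\in J .
\]
Multiply this element by the analogous one for $z'$. The product lies in $J^2$. It is the sum of $u$ and a combination of monomials with more variables than $u$. Hence $G(u)=0$.

\emph{Degree $2k+1$.} Let $G\in P_{2k+1}$ vanish on $J^2$, so that $x_a\circ G\in W'$ for all $a$. Suppose that $G(u)\neq0$. For each variable $x_a$ of $u$ there is then a codeword $m$ with $[u/x_a,m]\ge2k-1$. By \ref{S1} it does not depend on $a$. We claim that $m$ divides $u$. Otherwise $v=\gcd(u,m)$ has degree $2k-1$ and at least three variables. So some $x_a$ divides $v$ but not $u/v$, and then $[u/x_a,m]=2k-2$, a contradiction.

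Thus $G$ is supported on the monomials $mx_j$ with $m\in\Sigma$. Let $\alpha_{ij}$ be the coefficient of $D_{ij}F$ in $x_i\circ G$. If $i\neq j$ and $x_i$ divides $m\in\Sigma$, then
\[
G(mx_j)=(x_i\circ G)(mx_j/x_i)=\alpha_{ij}(m_j+1)c_m .
\]
By \ref{S3} any two variables divide a common codeword. So $\alpha_{ij}=\alpha_j$ does not depend on $i$, and $G=\sum_j\alpha_jD_jF$.

\emph{Higher degrees.} Let $G\in P_{2k+2}$ vanish on $J^2$ and suppose that $G(u)\ne0$. For each variable $x_a$ of $u$ the monomial $u/x_a$ is divisible by a codeword $m$, which again does not depend on $a$. As $\sigma(m)\ge4$, some $x_a$ divides $m$ but not $u/m$. Then $m$ does not divide $u/x_a$, a contradiction. So $J^2$ contains $S_{2k+2}$.
\end{proof}

\subsection{Limits of sparse forms}
The set $\GL_n\cdot W$ need not be closed, because the basis in which a form is sparse can degenerate. We show that this forces the rank of the catalecticant to drop.

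For $q\in\cQ$ let $\Gamma(q)$ be the Gram matrix of the vectors $X_i/|X_i|_q$. The forms for which $X_1,\dots,X_n$ are orthogonal make up a complete totally geodesic submanifold $\cA=\{q:\Gamma(q)=1\}$. Let $0\neq F\in W$ and $q\in\cA$. No two codewords differ by a factor $x_j/x_i$, so the operator $\rho$ of Subsection \ref{sub:hermitian} is diagonal, as in \cite{DK85}. By \eqref{eq:gradient}, the gradient of $\varphi_F$ is tangent to $\cA$ at every point of $\cA$. The next lemma says that the gradient is large on the boundary of a tube around $\cA$, whatever the coefficients of $F$ are.

\begin{lemma}\label{lem:barrier}
Let $0\ne F\in W$ and $q\in\cQ$. If $\|\Gamma(q)-1\|=1/64$, then $\|\nabla\varphi_F(q)\|\ge k/(256n)$.
\end{lemma}
\begin{proof}
Put $\delta=1/64$. Rescaling the $X_i$ does not change $W$, so we assume that $|X_i|_q=1$. Let $\langle\,,\rangle_0$ be the Hermitian form for which the $X_i$ are orthonormal, and view $\Gamma=\Gamma(q)$ as the operator with $\langle v,w\rangle_q=\langle\Gamma v,w\rangle_0$. For $U\in P_{2k}$ put
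\[
a(U)=\langle\Gamma^{\otimes2k}U,U\rangle_0=|U|_q^2,\qquad a'(U)=\langle(1\otimes\Gamma^{\otimes(2k-1)})U,U\rangle_0 .
\]
Then $a'(F)/a(F)=\tr(\rho\Gamma^{-1})$.

First let $U=X_1^{m_1}\cdots X_n^{m_n}$. As a tensor, $U=\frac1{2k}\sum_iX_i\otimes\partial U/\partial X_i$. Lemma \ref{lem:marcus} gives $|\partial U/\partial X_i|_q^2\le2km_i|U|_q^2$, and therefore
\[
a'(U)=\frac1{4k^2}\sum_i|\partial U/\partial X_i|_q^2\le a(U).
\]
Applying Lemma \ref{lem:marcus} to one factor of $U$ at a time, we also get $a(U)\ge|U|_0^2$.

Now write $F=\sum_{m\in\Sigma}\gamma_mU_m$, where the $U_m$ are monomials in the $X_i$ scaled so that $|U_m|_0=1$. We may assume that $\sum|\gamma_m|^2=1$. Put $\Gamma=1+\Theta$ and expand $\Gamma^{\otimes2k}$. By \ref{S1}, the terms in which $\Theta$ occurs fewer than $k/2$ times do not pair $U_m$ with $U_{m'}$ for $m\neq m'$. The sum of the other terms has operator norm at most $4^k\delta^{k/2}=2^{-k}$. Hence
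\[
\Big|a(F)-\sum_m|\gamma_m|^2a(U_m)\Big|\le2^{1-k},
\]
and the same estimate holds for $a'$. So $a'(F)-a(F)\le2^{2-k}$ and $a(F)\ge1/2$. By \eqref{eq:kn} we get
\[
\tr\big(\rho(\Gamma^{-1}-1)\big)\le2^{3-k}\le\frac{\delta^2}{4n}.
\]

The operator $\Gamma$ is $q$-self-adjoint and $\tr\Gamma=n$. Looking at its eigenvalues, we see that $\tr(\Gamma^{-1}-1)=\tr(\Gamma^{-1}+\Gamma-2)\ge\delta^2/2$ and $\|\Gamma^{-1}-1\|\le2\delta$. Thus
\[
\frac{\delta^2}{2n}-2\delta\,\Big\|\rho-\frac1n\Big\|\le\frac{\delta^2}{4n}.
\]
So $\|\rho-\frac1n\|\ge\delta/(8n)$, and we conclude by \eqref{eq:gradient}.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $F_\nu\in\GL_n\cdot W$ be a sequence converging to $F\in P_{2k}$. If $\rk\Cat(F)\ge r(\Sigma)$, then $F\in\GL_n\cdot W^\circ$.
\end{proposition}
\begin{proof}
Put $r=r(\Sigma)$ and $\eta=3\cdot10^{-4}k/n$, and fix $o_0\in\cQ$. We first show that there is a constant $C$ such that
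\begin{equation}\label{eq:coercive}
\varphi_{F_\nu}(q)\ge-\eta\dist(o_0,q)-C
\end{equation}
for all $q\in\cQ$ and all large $\nu$. Write $|F_\nu|_q=|e^\xi F_\nu|_{o_0}$ with $\|\xi\|=\dist(o_0,q)$. The $N_k$ eigenvalues of $\xi$ on $\Sym^kV$ have mean zero and mean square
\[
\frac{k(n+k)}{n(n+1)}\|\xi\|^2\le\frac{2k}{n}\|\xi\|^2 .
\]
Apply the Cauchy--Schwarz inequality to the $N_k-r$ largest of them. By \ref{S2} the sum of the $r$ smallest ones is at least $-\sqrt2\cdot10^{-4}(k/n)N_k\|\xi\|$. The catalecticant of $F_\nu$ is $F_\nu$ viewed in $\Sym^kV\otimes\Sym^kV$, and $e^\xi$ acts on both factors. So, with operator norms taken with respect to $o_0$,
\[
|e^\xi F_\nu|_{o_0}^{\,r}\ge\big\|\Lambda^r\Cat(e^\xi F_\nu)\big\|_{\mathrm{op}}\ge\exp\Big(-2\sqrt2\cdot10^{-4}\frac knN_k\|\xi\|\Big)\big\|\Lambda^r\Cat(F_\nu)\big\|_{\mathrm{op}} .
\]
The last factor converges to a positive number. Taking $r$-th roots gives \eqref{eq:coercive}.

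Fix a large $\nu$ and let $F_\nu\in g_\nu W$. Define $\Gamma_\nu$ and $\cA_\nu$ as above, using the basis $g_\nu X_1,\dots,g_\nu X_n$. For $o\in\cQ$ put
\[
\psi_o(q)=\varphi_{F_\nu}(q)+2\eta\sqrt{1+\dist(o,q)^2}.
\]
This function is strictly convex along geodesics. By \eqref{eq:coercive} it tends to infinity with $q$, locally uniformly in $o$. So it has a unique minimum point $q_\nu(o)$, which depends continuously on $o$. At this point
\[
\|\nabla\varphi_{F_\nu}\|\le2\eta<\frac{k}{256n}.
\]
By Lemma \ref{lem:barrier}, the continuous function $o\mapsto\|\Gamma_\nu(q_\nu(o))-1\|$ never takes the value $1/64$.

If $o\in\cA_\nu$, then $\nabla\psi_o$ is tangent to $\cA_\nu$ along $\cA_\nu$. So the minimum point of $\psi_o$ on $\cA_\nu$ is a critical point of $\psi_o$, and hence equals $q_\nu(o)$. Thus our continuous function vanishes on $\cA_\nu$. Since $\cQ$ is connected, it is less than $1/64$ everywhere.

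Now take $o=o_0$ and put $q_\nu=q_\nu(o_0)$. The inequality $\psi_{o_0}(q_\nu)\le\psi_{o_0}(o_0)$ and \eqref{eq:coercive} show that the sequence $q_\nu$ is bounded in $\cQ$. Rescale the vectors $g_\nu X_i$ to have $q_\nu$-length one, which does not change $g_\nu W$. After passing to a subsequence, the forms $q_\nu$ and these vectors converge. The Gram matrix of the limit vectors is within $1/64$ of the identity, so they form a basis. Thus $g_\nu$ converges to some $g\in\GL_n$, and $F\in gW$. The assumption on the rank gives $F\in gW^\circ$.
\end{proof}

\subsection{The connected component}
Put
\begin{equation}\label{eq:d}
d=r(\Sigma)+2\sum_{j<k}N_j=r(\Sigma)+\frac{2k}{n}N_k .
\end{equation}
By Lemmas \ref{lem:length} and \ref{lem:nonzero}, the ideal $f^\perp$ has colength $d$ for every $f\in\GL_n\cdot W^\circ+P_{<2k}$. Let $\cZ=\cZ(\Sigma)\subseteq\HG$ be the set of all translates of these ideals. It is the image of a morphism from $\Aff^n\times\GL_n\times W^\circ\times P_{<2k}$, so it is irreducible and constructible.

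\begin{theorem}\label{thm:component}
The set $\cZ$ is a connected component of $\HG$. The Hilbert scheme is smooth along $\cZ$, and no point of $\cZ$ is smoothable.
\end{theorem}
\begin{proof}
We first show that $\cZ$ is closed in $\HG$. As $\cZ$ is constructible, we may use the Euclidean topology. Let $[I_\nu]\in\cZ$ converge to a point $[I]$ of the Gorenstein locus. The supports converge, so after translating we assume that all these ideals are supported at the origin. Then $I_\nu^\perp$ converges to $I^\perp$ in the Grassmannian of $P_{\le2k}$. Write $I^\perp=S\circ f$ and choose $f_\nu\in I_\nu^\perp$ converging to $f$. For large $\nu$ we have $\dim S\circ f_\nu\ge d$, so $f_\nu$ generates $I_\nu^\perp$. Hence its top form $F_\nu$ lies in $\GL_n\cdot W^\circ$. The forms $F_\nu$ converge to the component $F$ of $f$ of degree $2k$. By \eqref{eq:length} and \eqref{eq:d} we have $\rk\Cat(F)\ge r(\Sigma)$. Proposition \ref{prop:limit} gives $F\in\GL_n\cdot W^\circ$, so $[I]\in\cZ$.

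Next we compare dimensions. The image of the differential of $\GL_n\times W^\circ\to P_{2k}$ at $(1,F)$ contains $W'$, so $\dim\GL_n\cdot W^\circ\ge|\Sigma|+n^2-n$. Each fibre of $f\mapsto f^\perp$ lies in a vector space of dimension $d$. Hence
\[
\dim\cZ\ge\dim P_{<2k}+(|\Sigma|+n^2-n)+n-d .
\]
By Lemma \ref{lem:length} and Proposition \ref{prop:square}, the right hand side bounds from above the dimension of the tangent space to the Hilbert scheme at every point of $\cZ$. So every point of $\cZ$ is smooth, and the only irreducible component of $\HG$ through it is $\cZ$. Thus $\cZ$ is open as well as closed.

The smoothable points of $\HG$ form an irreducible set containing the reduced schemes, and these do not lie in $\cZ$. So this set is disjoint from $\cZ$.
\end{proof}

\section{Construction of stiff codes}\label{sec:random}

In this section we prove the following.

\begin{theorem}\label{thm:existence}
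For every sufficiently large $n$ there is a stiff code with $k=\lfloor n^{0.66}\rfloor$.
\end{theorem}

We take a random set of monomials in which a monomial of degree $k$ has $b$ multiples on average. The number $b$ is large enough for the catalecticant to have almost full rank. It is also much smaller than $k$, so uncovered and private monomials are found among the divisors of any monomial with enough variables. Monomials with few variables have too few divisors for this, and we handle them by adding further codewords.

\subsection{The random code}
All estimates are for $n\to\infty$, and \emph{with high probability} means with probability $1-o(1)$. We put
\[
\lambda=\frac nk,\quad b=10^9\lambda,\quad p=\frac b{N_k},\quad L=\lceil e^{k^{0.54}}\rceil,\quad\tau=\lfloor k^{0.55}\rfloor,\quad T=e^{k^{0.57}},\quad t=2\lfloor k^{0.6}/2\rfloor .
\]
Then $k^{0.51}\le\lambda\le k^{0.52}$ and \eqref{eq:kn} holds. The \emph{weight} of a set $E\subseteq M_{2k}$ is $\wt(E)=p|E|$. By a \emph{multiple} of a monomial we always mean a multiple in $M_{2k}$. A quantity is \emph{negligible} if it is at most $k^{-ck}$ for a constant $c>0$. It stays negligible after multiplication by $e^{O(k)}$.

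We have $N_{j-1}/N_j=j/(n+j-1)$ and $N_k\ge\lambda^k$. We use three estimates repeatedly.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} For $h\ge0$, the multiples of a monomial of degree $k+h$ have weight at most $b\lambda^{-h}$.
\item\label{E2} For $j\le2k$, at least $e^{-\lambda}N_j$ monomials of degree $j$ are squarefree and avoid a given set of $O(k)$ variables. Indeed, their proportion is $e^{-O(k^2/n)}$ and $k^2/n=o(\lambda)$.
\item\label{E3} For $j\le2k$, the proportion of monomials of degree $j$ having degree at least $k/1000$ in a given set of $2k$ variables is at most $8^k(2/\lambda)^{k/1000}$, which is negligible. Hence it is also negligible among the monomials in \ref{E2}.
\end{enumerate}
For $m\in M_{2k}$ put
\[
B(m)=\{m'\in M_{2k}\setminus\{m\}:[m,m']>1.01k\}.
\]
As $m$ has at most $4^k$ divisors, $B(m)$ has negligible weight by \ref{E1}.

Call $z\in M_k$ \emph{thin} if $\sigma(z)\le\tau$. Call $m\in M_{2k}$ \emph{special} if it has a thin divisor, and \emph{almost special} if it has a divisor of degree $k-1$ with at most $4\tau$ variables. Special monomials are almost special.

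\begin{definition}\label{def:code}
Let $R\subseteq M_{2k}$ contain each monomial independently with probability $p$. For every $m\in R$ and every thin divisor $z$ of $m$ choose, independently and uniformly, a squarefree $\zeta\in M_k$ coprime to $m$. We call $\zeta$ a \emph{leaf} and $(m/z)\zeta$ a \emph{twin}. Let $\cT$ be the set of twins and put
\[
\Sigma=\cT\cup\{m\in R:\ B(m)\cap(R\cup\cT)=\emptyset\text{ and no leaf divides }m\}.
\]
\end{definition}

We will look for factorisations of monomials in the following families.

\begin{definition}
A \emph{cube} is an expression $u=z_0z_0'\prod_{l=1}^h\alpha_l\beta_l$, where $z_0,z_0'\in M_{k-h}$ and the $\alpha_l,\beta_l$ are $2h$ distinct variables, such that $\sigma(u)>\tau$ and $h\ge\sigma(u)/20$. Its $2^h$ \emph{vertices} are the factorisations $u=zz'$ obtained by multiplying, for each $l$, the monomial $z_0$ by one of $\alpha_l,\beta_l$ and $z_0'$ by the other. We call $z$ and $z'$ the \emph{halves} of the vertex.

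A monomial $m\in M_{2k}$ is \emph{left-heavy} if $z_0$ divides $m$ and at least $7h/4$ of the variables $\alpha_l,\beta_l$ divide $m/z_0$. We define \emph{right-heavy} monomials in the same way using $z_0'$. A monomial is \emph{heavy} if it is left-heavy or right-heavy.
\end{definition}

A heavy monomial satisfies $[m,u]\ge k+3h/4$. Two left-heavy monomials satisfy $[m,m']\ge k+h/2$. A monomial which is not left-heavy is divisible by $z$ for at most $2^{3h/4}$ vertices $u=zz'$. The last two statements also hold on the right.

\begin{lemma}\label{lem:G}
With high probability the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} Every $m\in R$ has $\sigma(m)\ge0.8k$.
\item\label{G2} There are at most $T$ almost special elements of $R$ and at most $T$ twins. Two distinct almost special elements of $R$ share at most $k/2$ variables.
\item\label{G3} Every leaf shares fewer than $k/1000$ variables with each other leaf and with each almost special element of $R$.
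\item\label{G4} For every cube, at most $400$ elements of $R$ are heavy.
\end{enumerate}
\end{lemma}
\begin{proof}
At most $(4\lambda)^{0.8k}8^k$ monomials of degree $2k$ have fewer than $0.8k$ variables. Since $p\le b\lambda^{-k}$, their weight is negligible. This gives \ref{G1}.

At most $e^{k^{0.56}}$ monomials of degree at most $k$ have at most $4\tau$ variables, and $pN_{k+1}\le2b\lambda$. So the expected numbers of almost special elements and of twins are $o(T)$. By \ref{E3}, the expected number of pairs violating the second part of \ref{G2} is negligible. Given \ref{G2}, we get \ref{G3} from \ref{E3} and a union bound.

For a cube with $\sigma(u)=\sigma$, the heavy monomials have weight at most $2\cdot4^hb\lambda^{-3h/4}\le k^{-h/3}\le k^{-\sigma/60}$. So $400$ of them lie in $R$ with probability at most $k^{-6\sigma}$. There are at most $n^\sigma(k+1)^{2\sigma}\sigma^{\sigma+1}\le k^{5\sigma}$ such cubes. Summing over $\sigma>\tau$ gives \ref{G4}.
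\end{proof}

Let $\cG$ be the event that \ref{G1}--\ref{G4} hold. We record its consequences.
\begin{itemize}
\item If $m$ is a twin, and $m'$ is another twin or an almost special element of $R$, then $[m,m']\le1.002k$ and the leaf of $m$ does not divide $m'$. This follows from \ref{G3}.
\item A twin has at least $1.7k$ variables, so its divisors of degree $k$ have at least $0.7k$ variables.
\item Condition \ref{S1} holds, and every leaf is private.
\item For a cube with $\sigma(u)\le k/2$, no twin is divisible by a divisor of $u$ of degree $k$. For a cube with $\sigma(u)>k/2$ we have $h/2>0.01k$, so at most two twins are heavy.
\end{itemize}

\subsection{The rank}

\begin{proposition}\label{prop:rank}
Condition \ref{S2} holds with probability at least $1/2-o(1)$.
\end{proposition}
\begin{proof}
With high probability $|R|\ge\ell:=\lfloor pN_{2k}/2\rfloor$. Condition on this event and let $m_1,\dots,m_\ell$ be the first elements of $R$ in a random order. They form a uniformly random sequence of distinct monomials. Put $U_0=M_k$ and
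\[
V_i=\{z\in U_{i-1}:z\text{ divides }m_i\text{ and }m_i/z\in U_{i-1}\},\qquad U_i=U_{i-1}\setminus V_i .
\]
Consider the catalecticant of the form supported on $R$ with indeterminate coefficients $c_m$, and let $\Delta_i$ be its principal minor on $V_i\cup\dots\cup V_\ell$. In this minor $c_{m_i}$ occurs exactly in the positions $(z,m_i/z)$ with $z\in V_i$. So the coefficient of $c_{m_i}^{|V_i|}$ in $\Delta_i$ is $\pm\Delta_{i+1}$. By descending induction $\Delta_1\ne0$, and $r(R)\ge N_k-|U_\ell|$.

No product of two elements of $U_{i-1}$ is one of $m_1,\dots,m_{i-1}$. So the conditional expectation of $|V_i|$ is at least $|U_{i-1}|^2/N_{2k}$. By Jensen's inequality, the expectations $a_i$ of $|U_i|$ satisfy $a_i\le a_{i-1}-a_{i-1}^2/N_{2k}$, which gives $a_\ell\le N_{2k}/\ell$. By Markov's inequality, $|U_\ell|\le5N_k/b$ with probability at least $1/2$.

Removing one monomial lowers $r$ by at most $4^k$, so $r(\Sigma)\ge r(R)-4^k|R\setminus\Sigma|$. The expected number of $m\in R$ with $B(m)\cap R\neq\emptyset$ is a negligible multiple of $pN_{2k}\le bN_k$. Every other element of $R\setminus\Sigma$ is a multiple of a leaf or lies in $B(m)$ for a twin $m$. Condition on the special elements of $R$ and on the leaves, and assume that there are at most $T$ of each. Then the expected number of such elements is at most $T+T(b+1)$. Hence $4^k|R\setminus\Sigma|\le N_k/b$ with high probability. Finally $6/b<10^{-8}k/n$.
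\end{proof}

\subsection{Exposing the code}
Each of the remaining conditions asks for a witness for each of $e^{O(k\log k)}$ configurations. For a fixed configuration we look for a witness by revealing $R$ gradually. To \emph{expose} a monomial is to learn whether it lies in $R$. To \emph{reveal the twins} is to expose all special monomials and learn all leaves. Given the history, the unexposed monomials lie in $R$ independently with probability $p$. At any stage, the \emph{known} monomials are the exposed elements of $R$, together with the twins if these have been revealed. We use two operations.
\begin{itemize}
\item To \emph{clear} a set $E$, we expose its unexposed elements one by one and stop if one of them lies in $R$. The operation succeeds if none does. This has probability at least $e^{-2\wt(E)}$.
\item Let $C$ be a set of unexposed monomials with $\wt(C)\le1$, and let a set $E(m)$ of weight at most $\omega$ be given for each $m\in C$. To \emph{search} in $C$, we expose its elements until we find some $m\in R$, and then clear $E(m)$. The operation succeeds if both steps do. This has probability at least $\frac12\wt(C)e^{-2\omega}$.
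\end{itemize}
Each operation adds at most two known monomials. We perform $O(L)$ operations for each configuration, so there are always at most $3T$ known monomials.

If the revealed data contradict $\cG$, we stop and count all further operations as successful. This only affects the complement of $\cG$, so we may use \ref{G1}--\ref{G4} for the revealed data. Suppose that each of $L'$ consecutive trials succeeds with conditional probability at least $p'$. By the Chernoff bound \cite[Appendix A]{AS16}, fewer than $p'L'/2$ of them succeed with probability at most $e^{-p'L'/8}$. In all our applications $p'L'\ge k^{1.01}$, which is enough for a union bound over the configurations.

Let $y$ be a monomial of degree between $k-t$ and $k+t$. We call it \emph{fresh} if it has degree less than $k/1000$ in the variables of each known monomial. The following remarks apply when $y$ ranges over all monomials of a given degree, or over a set as in \ref{E2}.
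\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} All but a negligible proportion of the monomials $y$ are fresh, by \ref{E3}.
\item\label{F2} A fresh $y$ divides no known monomial. If moreover $vy\in M_{2k}$, then $[vy,m]\le\deg v+k/1000\le1.01k$ for all known $m$. So $B(vy)$ contains no known monomial, and $vy\notin B(m)$ for known $m$.
\item\label{F3} Suppose that the twins are revealed, $\deg v\le k$, and $v$ is not a leaf. Then a leaf divides $vy$ for only a proportion $o(1)$ of the fresh $y$. Indeed, such a leaf shares more than $0.99k$ variables with $v$, and by \ref{G3} at most one leaf does. It has a variable not dividing $v$, and this variable has to divide $y$.
\end{enumerate}

\begin{proposition}\label{prop:S3}
Condition \ref{S3} holds with high probability.
\end{proposition}
\begin{proof}
Fix $e\in M_{k-1}$. If $\sigma(e)>4\tau$, reveal the twins. Call a multiple $ey$ a \emph{candidate} if $y$ is fresh and has degree less than $k/1000$ in the variables of $e$. If $\sigma(e)>4\tau$, we also require that $ey$ is not special and is divisible by no leaf.

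At every stage a proportion $1-o(1)$ of the multiples of $e$ are candidates. In view of \ref{E3}, \ref{F1} and \ref{F3}, we only need to count the special multiples when $\sigma(e)>4\tau$. If $ey$ is special, then $y$ has degree at least $3\tau$ in some set of $\tau$ variables. The proportion of such $y$ is at most
\[
\binom n\tau2^{4\tau}\Big(\frac2\lambda\Big)^{3\tau}\le\Big(\frac{400n}{\tau\lambda^3}\Big)^\tau=o(1).
\]

The multiples of $e$ have weight at least $b\lambda$. We perform $\lfloor b\lambda/4\rfloor$ searches in disjoint sets of candidates of weight between $1/2$ and $1$. For $E(ey)$ we take the union of $B(ey)$ and the multiples of $y$. Its weight is at most $1+10^9$. A new candidate is unexposed: if $ey_0$ was found earlier, then $ey\notin B(ey_0)$ by \ref{F2}, and $[ey,y_0]<k/500$. Each search succeeds with probability bounded below by a positive constant, and $\lambda^2\ge k^{1.02}$. So with high probability some search succeeds, for every $e$.

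Let $m=ey$ be the monomial found. By \ref{F2}, the set $B(m)$ misses $R$, and $m$ is the only multiple of $y$ in $R$. If $\sigma(e)>4\tau$, the same holds for $R\cup\cT$, so $m\in\Sigma$ and $y$ is private.

If $\sigma(e)\le4\tau$, then $m$ is almost special. On $\cG$ no twin lies in $B(m)$ and no leaf divides $m$, so $m\in\Sigma$. A twin $(m/z)\zeta$ is not divisible by $y$, because $\zeta$ is coprime to $y$ and $\deg y>k$. Any other twin shares at most $0.501k$ variables with $m$, whereas $\sigma(y)\ge0.8k-4\tau$. So $y$ is private.
\end{proof}

\subsection{Factorisations}

\begin{proposition}\label{prop:cube}
With high probability every cube has a vertex $u=zz'$ with the following properties.
\begin{enumerate}
\item Every codeword divisible by $z$ or $z'$ is heavy.
\item If $u\notin\Sigma$, then $z$ and $z'$ have substitute sets $\cY,\cY'$ consisting of squarefree monomials coprime to $u$, such that each $y\in\cY$ is coprime to each $y'\in\cY'$.
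\end{enumerate}
\end{proposition}
\begin{proof}
Fix a cube and expose all heavy monomials. If $\sigma(u)>k/2$, reveal the twins. Let $H$ be the set of known heavy monomials other than $u$, so $|H|\le402$. The \emph{complements} of a vertex $u=zz'$ are the monomials of the form $m/z$ or $m/z'$ with $m\in H$.

\emph{Step 1.} We choose $L$ distinct vertices one after another, and for each of them we clear the set of multiples of its halves. We choose each new vertex $u=zz'$ so that:
\begin{itemize}
\item every known multiple of $z$ is left-heavy, and every known multiple of $z'$ is right-heavy;
\item among the vertices chosen so far, including the new one, no complement equals a half.
\end{itemize}
The second requirement excludes $O(L)$ vertices, since $u\notin H$. The first excludes at most $2\cdot2^{3h/4}$ vertices for each known monomial. If $\sigma(u)\le k/2$, there are $O(L)$ known monomials and $h\ge\tau/20$. Otherwise there are at most $3T$ of them and $h\ge k/40$. So in both cases a choice is possible.

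Each clearing succeeds with probability at least $e^{-4b}$. We may thus assume that at least $Le^{-4b}/2$ vertices are successful. They satisfy (1). Here we use that no twin is divisible by a half when $\sigma(u)\le k/2$.

\emph{Step 2.} Reveal the twins, if this has not been done. By \ref{G3} an element of $H$ is divisible by at most two leaves. We discard the $O(1)$ successful vertices that have a leaf as a complement. Every complement $w$ of a remaining vertex has $\sigma(w)>2\tau$. Indeed, if $\sigma(u)\le k/2$, then $\sigma(w)\ge0.3k$ by \ref{G1}. Otherwise $\sigma(w)\ge3h/4$ by the first requirement in Step 1.

We go through the remaining vertices. For each of the at most $804$ complements $w$ of the current vertex, listed separately for its two halves, we perform one search. The candidates are the monomials $wy$ divisible by no leaf, where $y\in M_k$ is fresh, squarefree, and coprime to $u$, to all elements of $H$ and to the monomials $y$ already found for this vertex. For $E(wy)$ we take the union of $B(wy)$ and the multiples of $y$, which has weight at most $2b$. By \ref{E2}, \ref{F1} and \ref{F3} there are at least $e^{-\lambda}N_k/2$ candidates. We search in a set $C$ of $\lfloor e^{-2\lambda}N_k\rfloor$ unexposed ones. There are enough of these, for the following reasons.
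\begin{itemize}
\item A candidate is not heavy, since $[wy,u]\le k$. It is not divisible by a half from Step 1, since that half would equal $w$.
\item A candidate is not special. A thin divisor of $wy$ would have degree at least $k-\tau$ in common with $w$, forcing $\sigma(w)\le2\tau$.
\item A candidate lies in no earlier set $E(w_0y_0)$, since $y$ is fresh and $y_0$ is coprime to $w$.
\item An earlier set $C$ contains a candidate only if it was used for the same $w$. There are $O(1)$ such sets.
\end{itemize}

Each search succeeds with probability at least $e^{-5b}$. So all searches for a given vertex succeed with probability at least $e^{-4020b}$. As $b=o(\log L)$, with high probability this happens for some vertex of every cube. For such a vertex, \ref{F2} shows that each monomial $wy$ found is a codeword and that $y$ is private. If $u\notin\Sigma$, then every codeword divisible by a half lies in $H$. So the monomials $y$ form the required substitute sets.
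\end{proof}

\begin{corollary}\label{cor:S456}
Conditions \ref{S4}, \ref{S5} and \ref{S6} hold with high probability.
\end{corollary}
\begin{proof}
Assume $\cG$ and the conclusion of Proposition \ref{prop:cube}.

For \ref{S4}, let $u\in\Sigma$ and take a cube for $u$ with $h=\lfloor\sigma(u)/10\rfloor\ge0.07k$. By \ref{S1} the only heavy codeword is $u$. So both halves of the vertex from Proposition \ref{prop:cube} are private.

For \ref{S5}, note that by \ref{S1} at most one codeword $m$ satisfies $[m,u]\ge1.7k$. Choose two variables $z_0,z_0'$ of $u$, not dividing $m$ if $m$ exists. Pair up the other variables of $u$ to get a cube with $h=k-1$. No codeword is heavy for it, so both halves of the vertex are uncovered.

For \ref{S6}, suppose first that $\sigma(u)\le\tau$, and take any factorisation $u=zz'$ with $z,z'\in M_k$. Both factors are thin. Every codeword divisible by one of them lies in $R$, so the corresponding leaves form substitute sets. They are as required, because a leaf has $k>\tau$ variables.

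If $\sigma(u)>\tau$, choose a variable whose square divides $u$. Take a cube with $h=\lfloor\sigma(u)/10\rfloor$ in which this variable divides both $z_0$ and $z_0'$. For the vertex from Proposition \ref{prop:cube} we have $\sigma(u)<\sigma(z)+\sigma(z')$. On the other hand $\sigma(yz')=k+\sigma(z')$, $\sigma(zy')=\sigma(z)+k$ and $\sigma(yy')=2k$.
\end{proof}

\subsection{Chains of linked codewords}

\begin{proposition}\label{prop:S7}
Condition \ref{S7} holds with high probability.
\end{proposition}
\begin{proof}
The pair $(i,j)$ is part of each configuration below, and we omit it from the terminology. A \emph{core} is a squarefree monomial of degree $k-t$ divisible by $x_i$ and not by $x_j$. For a core $Y$ dividing an eligible monomial $m$ put
\[
D(m,Y)=\{m'\in M_{2k}\setminus\{m\}:[m',m/Y]\ge k+t/2\}.
\]
By \ref{E1} its weight is at most $\binom{k+t}{t/2}b\lambda^{-t/2}=o(1)$. We call $Y$ a \emph{good core} of $m$ if
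\[
(R\cup\cT)\cap D(m,Y)\subseteq B(m).
\]
We prove that the following three statements hold with high probability.
\begin{enumerate}[label=(\alph*)]
\item Every eligible monomial has a good core.
\item Any two cores that differ in one variable are good cores of a common eligible codeword.
\item Any two distinct eligible codewords with a common good core are linked to a common codeword.
\end{enumerate}
Any two cores are connected by exchanges of one variable at a time, so these statements imply \ref{S7}. In each of the three arguments we start by revealing the twins.

(a) Fix an eligible $m$. We repeat the following $k^2$ times: choose a core $Y$ dividing $m$ such that $D(m,Y)\setminus B(m)$ contains no known monomial, and clear this set. Each attempt succeeds with probability at least $1/2$, and a success gives a good core. To see that $Y$ can be chosen, let $m'\notin B(m)\cup\{m\}$ be known. At least $0.98k$ variables of $m$ do not divide $m'$. If $m'\in D(m,Y)$, then all but at most $t/2$ of them divide $Y$. This holds for a proportion at most $(2k)^{t/2}2^{-0.97k}=o(1/T)$ of the cores dividing $m$.

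(b) Let $Y,Y'$ be the two cores and let $v$ be their least common multiple. The candidates are the multiples $vy$ divisible by no leaf, where $y$ is fresh, squarefree and coprime to $vx_j$. They have weight at least $\frac12e^{-\lambda}pN_{k+t-1}\ge k^3$. We perform $k^2$ searches in disjoint sets of candidates of weight between $1/2$ and $1$, with
\[
E(vy)=B(vy)\cup D(vy,Y)\cup D(vy,Y').
\]
A candidate is squarefree, so it is not special. Since $y$ is fresh, a candidate lies in no earlier set $E(vy_0)$, and $E(vy)$ contains no known monomial. Each search succeeds with probability at least $1/5$, and a success gives the required codeword.

(c) Fix eligible monomials $m,m'$ with $[m,m']\le1.01k$ and a core $Y$ dividing both. Put
\[
\cJ=\{m,m'\}\cup B(m)\cup B(m')\cup D(m,Y)\cup D(m',Y).
\]
Let $A$ be the set of variables of $m$ not dividing $m'$, and $A'$ the set of variables of $m'$ not dividing $m$. Both have at least $0.98k$ elements. Consider the monomials
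\[
m''=Yaa'y,
\]
where $a$ and $a'$ are products of $t$ distinct variables from $A$ and $A'$ respectively, and $y\in M_{k-t}$ is squarefree and coprime to $mm'x_j$. By \ref{E2} their weight is at least
\[
b\,e^{-\lambda}\Big(\frac{0.98k}{t}\Big)^{2t}(2\lambda)^{-t}\ge k^{t/4}.
\]
To $m''$ we attach six \emph{tests}, namely the following monomials of degree $k$:
\[
\frac m{Ya},\qquad a'y,\qquad\frac{Yax_j}{x_i},\qquad\frac{m'}{Ya'},\qquad ay,\qquad\frac{Ya'x_j}{x_i}.
\]
Call $m''$ a candidate if $y$ is fresh, no leaf divides $m''$, and no test divides a known monomial outside $\cJ$.

At every stage a proportion $1-o(1)$ of the monomials $m''$ are candidates. Leaves are handled as in \ref{F3}: at most one leaf shares more than $0.99k$ variables with $Y$, and a fixed variable of this leaf outside $Y$ would have to divide $aa'y$. The tests containing a fresh $y$ divide no known monomial. Now let $m_0\notin\cJ$ be known.
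\begin{itemize}
\item Suppose that $m/(Ya)$ divides $m_0$. As $m_0\notin D(m,Y)$, the monomial $a$ is divisible by a fixed monomial of degree greater than $t/2$.
\item Suppose that $Yax_j/x_i$ divides $m_0$. As $m_0\notin B(m)$, at most $0.01k+t+1$ variables from $A$ divide $m_0$, and $a$ is a product of such variables.
\end{itemize}
Each of these holds for a proportion at most $e^{-t}=o(1/T)$ of the monomials $a$. The same applies to $a'$.

We perform $L$ searches in disjoint sets of candidates of weight between $1/2$ and $1$. For $E(m'')$ we take the union of $B(m'')$ and the multiples of the six tests, which has weight at most $7b$. A new candidate is unexposed. Indeed, it is not special. By freshness it lies in no earlier set $B(m_0'')$ and is divisible by no earlier $y_0$. It is not divisible by the other earlier tests either, because each of them contains $x_j$ or more than $t$ variables from $A$ or from $A'$. Each search succeeds with probability at least $e^{-14b}/4$. So with high probability some search succeeds, for every configuration.

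The monomial $m''$ found is a codeword, and every element of $R\cup\cT$ divisible by one of its tests lies in $\cJ\cup\{m''\}$. Suppose now that $m,m'$ are codewords and $Y$ is a good core of both. Then $\cJ\cap\Sigma=\{m,m'\}$ by \ref{S1}. Comparing the tests with $m$, $m'$ and $m''$, we see that $m/(Ya)$ and $a'y$ are private and that $Yax_j/x_i$ is uncovered. So $m$ and $m''$ are linked, with $w=Ya$. In the same way $m'$ and $m''$ are linked.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
By Lemma \ref{lem:G}, Propositions \ref{prop:rank}, \ref{prop:S3} and \ref{prop:S7} and Corollary \ref{cor:S456}, with probability at least $1/2-o(1)$ the event $\cG$ holds and the set $\Sigma$ from Definition \ref{def:code} is a stiff code.
\end{proof}

Together with Theorem \ref{thm:component}, this gives the main result.

\begin{corollary}\label{cor:main}
For every sufficiently large $n$ there is a $d$ such that $\HG$ has a smooth irreducible connected component containing no smoothable scheme. In particular $\HG$ is disconnected. One can take $d=(1+o(1))\binom{n+k-1}{k}$ with $k=\lfloor n^{0.66}\rfloor$.
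\end{corollary}

\subsection{The number of connected components}
We use the following bound of R\'onyai, Babai and Ganapathy \cite{RBG01}. Let $f_1,\dots,f_s$ be polynomials of degree at most $D$ in $N$ variables over a field. Then the set $\{i:f_i(x)\neq0\}$ takes at most $\binom{sD+N}{N}$ values as the point $x$ varies.

\begin{theorem}\label{thm:many}
There are integers $d=d(n)\to\infty$ such that $\HG$ has at least $\exp(d^{1-o(1)})$ connected components.
\end{theorem}
\begin{proof}
Put $K=N_k/(2\cdot4^k)$. By \ref{S2} a stiff code has at least $K$ elements, and $K\ge2T$. Fix a stiff code $\Sigma_0$. If $\cG$ holds and $\Sigma=\Sigma_0$, then all but at most $T$ elements of $\Sigma_0$ lie in $R$. This has probability at most $2^{|\Sigma_0|}p^{|\Sigma_0|/2}\le2^{-K}$. By the proof of Theorem \ref{thm:existence}, there are therefore at least $2^K/3$ stiff codes. At least $2^K/(3N_k)$ of them give the same number $d$ in \eqref{eq:d}.

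Fix one of these codes $\Sigma_0$ and a form $F\in W^\circ$ for it. Suppose that $\cZ(\Sigma_1)=\cZ(\Sigma_0)$. The ideal $F^\perp$ determines $F$ up to a scalar, so by Lemma \ref{lem:nonzero} the code $\Sigma_1$ is the support of $gF$ for some $g\in\GL_n$. The coefficients of $gF$ are $N_{2k}$ polynomials of degree $2k$ in the entries of $g$. So there are at most
\[
\binom{2kN_{2k}+n^2}{n^2}=e^{O(n^2k\log n)}=2^{o(K)}
\]
possibilities for $\Sigma_1$. Hence we obtain at least $2^{K(1-o(1))}$ distinct connected components. Finally $d=(1+o(1))N_k$ and $N_k\ge\lambda^k$, so $K=d^{1-o(1)}$.
\end{proof}

\begin{thebibliography}{HJNY22}

\bibitem[AS16]{AS16} Noga Alon and Joel H. Spencer. The probabilistic method. Fourth edition. Wiley, Hoboken, NJ, 2016.

\bibitem[BH99]{BH99} Martin R. Bridson and Andr\'e Haefliger. Metric spaces of non-positive curvature. Grundlehren der mathematischen Wissenschaften, 319. Springer, Berlin, 1999.

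\bibitem[BB14]{BB14} Weronika Buczy\'nska and Jaros{\l}aw Buczy\'nski. Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes. J. Algebraic Geom. 23 (2014), 63--90.

\bibitem[CJN15]{CJN15} Gianfranco Casnati, Joachim Jelisiejew and Roberto Notari. Irreducibility of the Gorenstein loci of Hilbert schemes via ray families. Algebra Number Theory 9 (2015), 1525--1570.

\bibitem[Cid26]{Cid26} Yairon Cid-Ruiz. Disconnected multigraded Hilbert schemes on $\mathbb{P}^2\times\mathbb{P}^1$. arXiv:2608.07704.

\bibitem[DK85]{DK85} Jiri Dadok and Victor Kac. Polar representations. J. Algebra 92 (1985), 504--524.

\bibitem[EI78]{EI78} Jacques Emsalem and Anthony Iarrobino. Some zero-dimensional generic singularities; finite algebras having small tangent space. Compositio Math. 36 (1978), 145--188.

\bibitem[Har66]{Har66} Robin Hartshorne. Connectedness of the Hilbert scheme. Publ. Math. Inst. Hautes \'Etudes Sci. 29 (1966), 5--48.

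\bibitem[Har10]{Har10} Robin Hartshorne. Deformation theory. Graduate Texts in Mathematics, 257. Springer, New York, 2010.

\bibitem[HJNY22]{HJNY22} Marc Hoyois, Joachim Jelisiejew, Denis Nardin and Maria Yakerson. Hermitian K-theory via oriented Gorenstein algebras. J. Reine Angew. Math. 793 (2022), 105--142.

\bibitem[Iar84]{Iar84} Anthony Iarrobino. Compressed algebras: Artin algebras having given socle degrees and maximal length. Trans. Amer. Math. Soc. 285 (1984), 337--378.

\bibitem[IK99]{IK99} Anthony Iarrobino and Vassil Kanev. Power sums, Gorenstein algebras, and determinantal loci. Lecture Notes in Mathematics, 1721. Springer, Berlin, 1999.

\bibitem[Jel19]{Jel19} Joachim Jelisiejew. Elementary components of Hilbert schemes of points. J. Lond. Math. Soc. (2) 100 (2019), 249--272.

\bibitem[KN79]{KN79} George Kempf and Linda Ness. The length of vectors in representation spaces. In: Algebraic geometry (Copenhagen, 1978), 233--243. Lecture Notes in Mathematics, 732. Springer, Berlin, 1979.

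\bibitem[KM98]{KM98} Jan O. Kleppe and Rosa M. Mir\'o-Roig. The dimension of the Hilbert scheme of Gorenstein codimension 3 subschemes. J. Pure Appl. Algebra 127 (1998), 73--82.

\bibitem[Mar63]{Mar63} Marvin Marcus. The permanent analogue of the Hadamard determinant theorem. Bull. Amer. Math. Soc. 69 (1963), 494--496.

\bibitem[Osz26]{Osz26} Piotr Oszer. Deformations of the connected sum of Gorenstein algebras. arXiv:2601.03179.

\bibitem[RBG01]{RBG01} Lajos R\'onyai, L\'aszl\'o Babai and Murali K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. J. Amer. Math. Soc. 14 (2001), 717--735.

\bibitem[San05]{San05} Francisco Santos. Non-connected toric Hilbert schemes. Math. Ann. 332 (2005), 645--665.

\bibitem[Sza23]{Sza23} Robert Szafarczyk. New elementary components of the Gorenstein locus of the Hilbert scheme of points. Comm. Algebra 51 (2023), 2688--2704.

\end{thebibliography}
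\end{document}
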